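# Localization and the Gaussian free field limit for gradient surfaces with an arbitrary even potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour $\nabla\phi$ model on $\mathbb Z^d$, with real or integer heights, for any even potential $U$ that is bounded below and has $0<\int e^{-U}<\infty$. No convexity, monotonicity or regularity is assumed, and hard constraints are allowed. For $d\ge3$ we prove that there is a translation-invariant Gibbs measure for the heights. This is the infinite-volume form of the Brascamp–Lieb–Lebowitz localization conjecture. If $\int t^2e^{-U}<\infty$, we prove for every $d\ge2$ that the scaling limit is an isotropic Gaussian free field, which is non-degenerate for real heights. As corollaries, uniform homomorphisms $\mathbb Z^d\to\mathbb Z$ with zero boundary values are localized for all $d\ge3$, and the planar discrete Gaussian model converges to the free field throughout its delocalized phase.

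## 1. Introduction

Let $d\ge2$, and let $\mathbb S$ be $\mathbb R$ or $\mathbb Z$, with Lebesgue or counting measure $dt$. The $\nabla\phi$ model is the formal measure
$$\exp\Big(-\sum_{x\sim y}U(\phi_x-\phi_y)\Big)\prod_x d\phi_x,\qquad \phi:\mathbb Z^d\to\mathbb S .$$
Brascamp, Lieb and Lebowitz [BLL] conjectured that real surfaces are localized in $d\ge3$ for essentially every even $U$. The scaling limit is also conjectured to be a Gaussian free field (GFF) for every $U$.

### 1.1 Previous results

*Localization* is known for uniformly convex $U$ [BLL] and for classes of degenerate convex $U$ on the torus [MaP, Da]. Sellke [Se] proved it when $U'(t)\ge\min(\varepsilon t,(1+\varepsilon)/t)$ for $t>0$. These results do not cover general double wells. Nor do they cover the hammock potential, which is $0$ on $[-1,1]$ and $\infty$ elsewhere; for it, a logarithmic lower bound on the variance is known in $d=2$ [MiP].

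*The GFF limit* is known for uniformly convex $U$ [NS, GOS], for certain Gaussian mixtures [BS], for the continuous solid-on-solid model [AW], and in perturbative regimes. The most general non-perturbative result I know is due to Buchholz, Cotar and Schweiger [BCS]. It assumes that $U\in C^2$, that $U'(t)\ge\varepsilon t$ for $t>0$, and that $U''$ is bounded.

*For integer heights*, uniform homomorphisms are known to be localized in high dimensions [Pe, GKRS], and this is conjectured for all $d\ge3$ [CPST]. The GFF limit of the planar discrete Gaussian model is known at high temperature [BPR].

### 1.2 Results

Call $U:\mathbb S\to(-\infty,\infty]$ **admissible** if it is even, measurable and bounded below, and $0<\int e^{-U}<\infty$. Put $f=e^{-U}$. After adding a constant to $U$, we assume $f\le1$ and $\int f\le1$.

Call an admissible $U$ **soft** if it is finite everywhere and $\{\hat f\neq0\}$ is dense. Every finite admissible $U$ of at least linear growth is soft, because $\hat f$ is then analytic.

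A *gradient measure* is a law on $\mathbb S^{\mathbb Z^d}$ modulo additive constants. It is *periodic* if it is invariant under a finite-index group of translations. For a finite connected graph $\Lambda$, with one height pinned to $0$, set
$$\mathsf m_\Lambda(d\phi)=\prod_{xy\in E(\Lambda)}f(\phi_x-\phi_y)\,d\phi,\qquad \mathsf F_\Lambda(\mu)=H(\mu_\Lambda\,|\,\mathsf m_\Lambda),$$
where $H$ is relative entropy. The specific free energy of a periodic $\mu$ is $\mathsf F(\mu)=\lim|\Lambda|^{-1}\mathsf F_\Lambda(\mu)$, along cubes. Let $\mathsf F_*$ be its infimum.

A *minimizer* is a periodic $\mu$ with $\mathsf F(\mu)=\mathsf F_*$. An **equilibrium state** is a translation-invariant minimizer. Equilibrium states are gradient Gibbs measures, and they include all limits of the model on even tori (Section 2). The model can have several phases [BK1].

Let $R(x)=1$ if $d\ge3$, and $R(x)=\log(2+|x|)$ if $d=2$. We write $\bar dk$ for Lebesgue measure divided by $2\pi$ in each variable.

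**Theorem 1.** *Let $d\ge2$ and let $U$ be admissible. There is an ergodic equilibrium state $\mu$ with properties (a)–(c). If $U$ is soft, every ergodic equilibrium state has them.*

*(a) For all $\lambda\in\mathbb R$ and $x\in\mathbb Z^d$,*
$$\mathbb E[1-\cos\lambda(\phi_x-\phi_0)]\le C_d\,R(x)\;\mathbb E[1-\cos\lambda(\phi_{e_1}-\phi_0)].$$
*If $d\ge3$, the differences $\phi_x-\phi_0$ are tight, and $\mu$ is the gradient of a translation-invariant Gibbs measure on $\mathbb S^{\mathbb Z^d}$.*

*(b) Suppose $\int t^2e^{-U}<\infty$. Then*
$$\mathbb E(\phi_x-\phi_0)^2\le C_dR(x)\,\mathbb E(\phi_{e_1}-\phi_0)^2<\infty .$$
*There is $\kappa\in[0,\infty)$ such that, for every $h\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, as $L\to\infty$,*
$$\Phi_L(h):=L^{-d/2}\sum_{x,i}h_i(x/L)(\phi_{x+e_i}-\phi_x)\ \Longrightarrow\ \mathcal N\Big(0,\ \kappa\int\frac{|k\cdot\hat h(k)|^2}{|k|^2}\,\bar dk\Big),$$
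*and the variances converge. If $d=2$, then $\mathbb E(\phi_x-\phi_0)^2=(\kappa/\pi+o(1))\log|x|$.*

*(c) If $\mathbb S=\mathbb R$, then $\kappa>0$ in (b).*

For convex $U$ on $\mathbb R$, including the hammock, the ergodic minimizer of slope zero is unique [Sh, Chapter 8]. Theorem 1 therefore describes that state.

Write $\mathbb E^0_\Lambda$ for the model on $\Lambda$ with zero boundary values.

**Corollary 2.** *For uniform homomorphisms $\mathbb Z^d\to\mathbb Z$ (neighbouring heights differ by exactly $1$) and every $d\ge3$, we have $\sup_\Lambda\mathbb E^0_\Lambda\phi_0^2<\infty$. The supremum is over all finite $\Lambda\ni0$ whose outer boundary lies in the even sublattice.*

**Corollary 3.** *Let $d=2$, $\mathbb S=\mathbb Z$ and $U(t)=\beta t^2$. If $\sup_\Lambda\mathbb E^0_\Lambda\phi_0^2=\infty$, then every ergodic equilibrium state converges to a GFF with $\kappa>0$. By [La], this includes the critical $\beta$.*

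**Scope.** Theorem 1 concerns infinite volume and zero tilt. I do not prove the finite-volume, zero-boundary form of the conjecture of [BLL] for general $U$; Corollary 2 is the only zero-boundary bound obtained here. When $U$ is not soft, the theorem provides one ergodic equilibrium state and says nothing about any others.

### 1.3 Method and credit

A **mirror** is a hyperplane $\{\ell\cdot x=n\}$ with $n\in\mathbb Z$ and normal $\ell\in\{\pm e_i\}\cup\{\pm e_i\pm e_j:i\ne j\}$. Put $\alpha=2\ell/|\ell|^2$. The reflection $\theta x=x-(\ell\cdot x-n)\alpha$ is an automorphism of $\mathbb Z^d$, and no edge joins the two open sides. Reflections in consecutive parallel mirrors compose to the translation $\tau_\alpha$.

Let $\mathcal F_A=\sigma(\phi_x-\phi_y:x,y\in A)$. A translation-invariant gradient measure is **mirror positive** if, for every mirror, it is $\theta$-invariant and
$$\mathbb E[\overline{\theta F}\,F]\ge0\qquad\text{for all }F\in L^2(\mathcal F_{\{\ell\cdot x\ge n\}}).$$

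The classical infrared bound [FSS] reflects through edges, which requires a positivity condition on the interaction. We reflect only through vertices, but we use the coordinate and diagonal mirrors together. Section 3 shows that equilibrium states are mirror positive, by folding and unique continuation. Sections 4 and 5 derive an infrared bound and a central limit theorem from this.

Several ingredients have precedents.

- Spectral representations in one direction, and their monotonicity, are classical; see [ADC].
- A spectral representation is used for the GFF limit of the six-vertex model in [DKLM].
- The preprint [Rot] uses axial and diagonal reflection positivity to prove isotropy of two-point functions in Ising, Potts and $O(N)$ models. Proposition 4.3 is a statement of that kind.
- Surgery that preserves free energy is Sheffield's idea [Sh].
- Lemma 2.3 is in the spirit of [BK2, HP].
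- The martingale approximation is in the spirit of [KV], and the splitting in Section 6 is in the spirit of [ISV].

## 2. Free energy

Relative entropy with respect to a measure of mass at most $1$ is nonnegative. Let $\Lambda_i$ be disjoint connected subgraphs of a finite connected graph $\Gamma$. Join them by a spanning tree of the contracted graph, and bound all other weights by $1$. Superadditivity of relative entropy with respect to a product gives
$$\mathsf F_\Gamma\ge\sum_i\mathsf F_{\Lambda_i}.\tag{2.1}$$

For $x\notin A$ with a neighbour in $A$, measure heights from a vertex of $A$ and put
$$\mathsf I_\mu(x|A)=\mathbb E\,H\Big(\mathrm{Law}(\phi_x\mid\mathcal F_A)\ \Big|\ \prod_{y\in A,\,y\sim x}f(t-\phi_y)\,dt\Big)\ge0 .$$
This is increasing in $A$, by convexity and $f\le1$. It is continuous along increasing sequences of sets.

Let $\prec$ be any translation-invariant total order on $\mathbb Z^d$. In a box, every vertex except the least has an earlier neighbour. The chain rule therefore shows that the limit defining $\mathsf F$ exists, and that
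$$\mathsf F(\mu)=\text{the average over a period of }\ \mathsf I_\mu(x\,|\,\{y\prec x\}).\tag{2.2}$$
For translation-invariant $\mu$ it also gives $\mathsf F(\mu)=\sup_\Lambda\mathsf F_\Lambda(\mu)/|\Lambda|$ over cubes.

Invariant events are measurable with respect to any half-space, up to null sets. So (2.2), with the lexicographic order, shows that $\mathsf F(\mu)$ is the average of $\mathsf F$ over the ergodic components of $\mu$. Hence almost all ergodic components of an equilibrium state are equilibrium states.

Let $\mathbb T=(\mathbb Z/2n\mathbb Z)^d$ with $n\ge2$. Let $Z_{\mathbb T}$ be the mass of $\mathsf m_{\mathbb T}$, and put $\mu_{\mathbb T}=\mathsf m_{\mathbb T}/Z_{\mathbb T}$.

**Lemma 2.1.**

*(i) $Z_{\mathbb T}\ge c^{|\mathbb T|}$ for some $c=c(f)>0$.*

*(ii) Let $\nu$ be a gradient law on $\Lambda=[0,n]^d$. There is a law $\tilde\nu$ on $\mathbb T$ whose restrictions to the $2^d$ mirror images of $\Lambda$ are the mirror images of $\nu$, and such that $\mathsf F_{\mathbb T}(\tilde\nu)\le(2+1/n)^d\,\mathsf F_\Lambda(\nu)$.*

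*(iii) The measures $\mu_{\mathbb T}$ are tight, their limit points are equilibrium states, and $-|\mathbb T|^{-1}\log Z_{\mathbb T}\to\mathsf F_*<\infty$.*

*Proof.* (i) The function $w(\omega)=\int\prod_{i=1}^{2d}f(t-\omega_i)\,dt$ is continuous, by continuity of translations in $L^1$, and $w(0)>0$. Restrict the even heights to a small neighbourhood of $0$ and integrate out the odd ones.

(ii) We double in one direction at a time. Consider a law with $\mathsf F_\Gamma<\infty$ on $\Gamma=\{0,\dots,n\}\times\Gamma'$, where $\Gamma'$ is connected and $|\Gamma'|\ge n+1$. Glue two copies along $\partial=\{0,n\}\times\Gamma'$, conditionally independently given $\mathcal F_\partial$.

Given $\phi_\partial$, let $z$ be the partition function of the edges not contained in $\partial$. Let $J\ge0$ be the mean relative entropy of the conditional law of the interior with respect to its Gibbs law. The doubled law has free energy $\mathsf F_\Gamma+J-\mathbb E\log z$.

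Put $q_v=f^{*n}(\phi_{(n,v)}-\phi_{(0,v)})\le1$ and $a_v=-\mathbb E\log q_v$. Then $z\le\prod_vq_v$. The edge weights within $\partial$, multiplied by $q_v$, have total mass at most $1$. The chain rule therefore gives, for each $v$,
$$\mathsf F_\Gamma\ge J+\mathbb E\log(q_v/z)\ge\sum_{v'\ne v}a_{v'}.$$
Choose $v$ minimizing $a_v$. Then $a_v\le\mathsf F_\Gamma/n$, so $J-\mathbb E\log z\le(1+1/n)\mathsf F_\Gamma$.

(iii) Since $-\log Z_{\mathbb T}\le\mathsf F_{\mathbb T}(\tilde\nu)$, part (ii) gives $\limsup(-|\mathbb T|^{-1}\log Z_{\mathbb T})\le\mathsf F_*$. For a fixed cube $\Lambda$, (2.1) gives
$$\mathsf F_\Lambda(\mu_{\mathbb T})/|\Lambda|\le-(1+o(1))|\mathbb T|^{-1}\log Z_{\mathbb T}.$$
The right side is bounded by (i), which gives tightness. Lower semicontinuity of relative entropy gives the remaining claims. ∎

**Lemma 2.2.** *Every minimizer $\nu$ is a gradient Gibbs measure.*

*Proof.* Let $A$ be finite. Let $B$ be a cube containing $A$ and its neighbours, with side a multiple of the period. Let $\delta$ be the mean relative entropy of $\mathrm{Law}(\phi_A\mid\mathcal F_{B\setminus A})$ with respect to the Gibbs kernel.

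Tile $\mathbb Z^d$ by translates of $B$, and resample all the corresponding copies of $A$ from their Gibbs kernels. By the chain rule and superadditivity, the resulting periodic measure has free energy at most $\mathsf F(\nu)-\delta/|B|$. Thus $\delta=0$. Now let $B\uparrow\mathbb Z^d$. ∎

**Lemma 2.3.** *Let $Q=\{-1,0,1\}^d$. For every equilibrium state, every $\mathcal F_Q$-measurable $G\ge0$, and every finite $I\subset4\mathbb Z^d$,*
$$\mathbb E\prod_{x\in I}\tau_xG\le\Big(C\int G\,d\mathsf m_Q\Big)^{|I|}.$$
*The constant $C$ depends only on $d$ and the constant $c$ of Lemma 2.1(i).*

*Proof.* We may assume that $G$ is bounded. Summing its $2^d$ mirror images, we may also assume that it is invariant under coordinate reflections. Translate $I$ so that it consists of centres of blocks $[0,4]^d+4y$ inside $[0,M]^d$, where $4\mid M$. Take $n$ divisible by $M$.

The measure $\mu_{\mathbb T}$ is reflection positive through coordinate planes of vertices. The chessboard estimate (see [Bi, Section 5]) bounds the $\mu_{\mathbb T}$-mean of a product of $j$ copies of $G$, in distinct blocks, by $z^j$. Here $z^{|\mathbb T|/4^d}$ is the mean of the product over all blocks. The copies of $Q$ are disjoint, so the spanning-tree bound and Lemma 2.1(i) give $z\le z_0:=c^{-4^d}\int G\,d\mathsf m_Q$.

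Let $\tilde G=\prod_{x\in I}\tau_xG$. Let $\tilde G_1,\dots,\tilde G_K$, with $K=(2n/M)^d$, be its $M\mathbb Z^d$-translates in $[0,n]^d$ together with their mirror images in $\mathbb T$. Expanding the product gives
$$\mathbb E_{\mu_{\mathbb T}}\prod_j(1+\varepsilon\tilde G_j)\le(1+\varepsilon z_0^{|I|})^K.$$
For an equilibrium state $\mu$, Lemma 2.1(ii) and (iii) give $H(\tilde\mu|\mu_{\mathbb T})=o(K)$. The entropy inequality then yields
$$\mathbb E_\mu\log(1+\varepsilon\tilde G)\le\log(1+\varepsilon z_0^{|I|}).$$
Divide by $\varepsilon$ and let $\varepsilon\to0$. ∎

In particular, the increment $\xi$ along any edge satisfies
$$\mathbb E\,g(\xi)\le C\int gf\quad(g\ge0),\qquad\quad \mathbb E[1/f(\xi)]\le C\quad\text{if }f>0.\tag{2.3}$$
The second bound holds because $Q$ remains connected when one edge is removed.

## 3. Equilibrium states are mirror positive

### 3.1 Folding

Fix a normal $\ell$ and a minimizer $\mu$ that is invariant under $N\mathbb Z^d$. Let
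$$\Sigma_j=\{x:\ jN\le\ell\cdot x\le(j+1)N\}.$$
Successive reflections in the mirrors $\ell\cdot x\in N\mathbb Z$ carry $\Sigma_0$ to $\Sigma_j$, and carry $\mu$ to a measure $\mu_j$.

The measures $\mu_{j-1}$ and $\mu_j$ agree on their common mirror. So there is a gradient measure $\nu$ that equals $\mu_j$ on each $\Sigma_j$, and under which the two sides of each of these mirrors are conditionally independent given the height differences on the mirror. Call $\nu$ the **fold** of $\mu$.

The fold is periodic. Given $\mathcal F_{\{\ell\cdot x=0\}}$, its two sides are independent and, after reflection, identically distributed. Hence it is reflection positive in that mirror.

**Lemma 3.1.** *The fold of a minimizer is a minimizer.*

*Proof.* Order $\mathbb Z^d$ first by $\ell\cdot x$ and then lexicographically. Suppose $jN<\ell\cdot x\le(j+1)N$. All earlier neighbours of $x$ lie in $\Sigma_j$. By conditional independence and monotonicity,
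$$\mathsf I_\nu(x\,|\,\{y\prec x\})=\mathsf I_{\mu_j}(x\,|\,\{y\prec x\}\cap\Sigma_j)\le\mathsf I_{\mu_j}(x\,|\,\{y\prec x\}).$$
By (2.2), the average of the right side over these $x$ is $\mathsf F(\mu_j)=\mathsf F_*$. ∎

### 3.2 Unique continuation

**Lemma 3.2.** *Let $U$ be soft. Let $\nu,\nu'$ be gradient Gibbs measures under which $1/f(\phi_x-\phi_y)$ is integrable for every edge $xy$. If they agree on $\mathcal F_{\{0\le x_1\le1\}}$, then $\nu=\nu'$.*

*Proof.* Suppose they agree on $\mathcal F_A$, and that $x\in A$ has exactly one neighbour $y$ outside $A$. We show that they agree on $\mathcal F_{A\cup\{y\}}$.

Pin another neighbour of $x$, and write $\omega=\phi_{A\setminus\{x\}}$. Let $q_\omega(t)>0$ be the probability density proportional to $\prod_{z\sim x,\,z\neq y}f(t-\omega_z)$. By the Gibbs property at $x$, the $\nu$-law of $(\omega,\phi_y,\phi_x)$ has the form
$$\gamma(d\omega,du)\,q_\omega(t)\,f(t-u)\,dt .$$
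The mass of $\gamma$ is $\mathbb E_\nu[1/f(\phi_x-\phi_y)]<\infty$. Define $\gamma'$ in the same way from $\nu'$.

The laws of $(\omega,\phi_x)$ agree. Dividing by $q_\omega(t)$ gives $f*\gamma(E,\cdot)=f*\gamma'(E,\cdot)$ almost everywhere, for each measurable set $E$. So the Fourier transforms of the finite measures $\gamma(E,\cdot)$ and $\gamma'(E,\cdot)$ agree on a dense set, and hence everywhere. Thus $\gamma=\gamma'$.

Now add the vertices of the layer $x_1=2$ one at a time, then those of $x_1=3$, and so on. Do the same on the other side. ∎

**Theorem 3.3.** *If $U$ is soft, every equilibrium state is mirror positive. Moreover, the two sides of each coordinate mirror are conditionally independent given the height differences on it.*

*Proof.* Let $\mathcal M$ be the class of minimizers under which $1/f(\phi_x-\phi_y)$ is integrable for every edge. It contains all equilibrium states, by (2.3). It is closed under lattice automorphisms. It is closed under folding, by Lemma 3.1 and because each edge lies in some slab. Its members are Gibbs, by Lemma 2.2.

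Fold $\mu\in\mathcal M$ with $\ell=e_1$. The fold agrees with $\mu$ on $\Sigma_0$, so it equals $\mu$ by Lemma 3.2. Thus every member of $\mathcal M$ is invariant, Markov and reflection positive in every coordinate mirror. In particular, *every member of $\mathcal M$ is invariant under $2\mathbb Z^d$*.

Now let $\mu$ be an equilibrium state and let $\ell$ be diagonal. Let $\nu_N\in\mathcal M$ be the fold with slabs of width $N$. Both $\nu_N$ and $\mu$ are $2\mathbb Z^d$-invariant, and they agree on $\Sigma_0$. So they agree on any given finite set once $N$ is large. Each $\nu_N$ is invariant and reflection positive in $\{\ell\cdot x=0\}$. Hence so is $\mu$. ∎

### 3.3 General potentials

**Lemma 3.4.** *Let $\mu$ be mirror positive. Almost all of its ergodic components are mirror positive. If $\mu$ is ergodic, it is ergodic under $\tau_{e_2}$ alone.*

*Proof.* Let $G\in L^2$ be real and $\tau_v$-invariant, and take a mirror with $\ell\cdot v\neq0$. Approximate $G$ by local functions and translate them along $v$. This shows that $G$ is measurable with respect to each side of the mirror.

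The same is then true of $G'=G-\theta G$. Hence $0\le\mathbb E[G'\,\theta G']=-\|G'\|_2^2$, so $G=\theta G$. This holds for all parallel mirrors, so $G$ is $\tau_\alpha$-invariant.

Taking $v=e_2$ and $\ell=e_2+e_j$, for $j\neq2$, proves the second claim. For an invariant event $I$, we obtain $\mathbb E[1_I\theta F]=\mathbb E[1_IF]$. For $F$ on one side of the mirror, positivity applied to $1_IF$ gives $\mathbb E[1_I\overline{\theta F}F]\ge0$. This proves the first claim. ∎

Let $\theta_n$ be the reflection in $\{x_1=n\}$. For the central limit theorem we need a weak form of the Markov property.

**(M)** The field can be realized on a space with a filtration $\mathcal G_n\supseteq\mathcal F_{\{x_1\le n\}}$, $n\in\mathbb Z$, such that
$$\|\mathbb E[X\mid\mathcal G_n]\|_2^2=\mathbb E[X\,\theta_nX]$$
for every real linear combination $X$ of height differences in $\{x_1\ge n\}$.

If $U$ is soft and $\int t^2f<\infty$, Theorem 3.3 gives (M) for every equilibrium state.

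**Proposition 3.5.** *Every admissible $U$ has an ergodic, mirror-positive equilibrium state. If $\int t^2f<\infty$, it can be chosen to satisfy (M).*

*Proof.* Normalize so that $f\le\frac12$ and $\int f\le\frac12$. Put $f_\varepsilon=f+\varepsilon e^{-|t|}$ for $0<\varepsilon<\frac18$. The Fourier transform of $e^{-|t|}$ is positive, so the zero sets of the $\hat f_\varepsilon$ are pairwise disjoint. Hence $f_\varepsilon$ is soft for all but countably many $\varepsilon$.

Take equilibrium states $\mu_\varepsilon$ along such a sequence $\varepsilon\to0$. Since $f_\varepsilon\ge f$, the constant in (2.3) is uniform. So a subsequence converges to a mirror-positive measure $\mu$. Joint lower semicontinuity of relative entropy gives, for every cube,
$$\mathsf F^f_\Lambda(\mu)\le\liminf\mathsf F_\Lambda^{f_\varepsilon}(\mu_\varepsilon)\le|\Lambda|\liminf\mathsf F_*^{f_\varepsilon}\le|\Lambda|\,\mathsf F_*^f .$$
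Thus $\mu$ is an equilibrium state. Almost all of its ergodic components are mirror-positive equilibrium states.

Now suppose $\int t^2f<\infty$. Under $\mu_\varepsilon$, for $x_1\ge n$, define $\chi_{n,x}=\mathbb E[\phi_x-\phi_{ne_1}\mid\mathcal F_{\{y_1=n\}}]$. Put
$$\mathcal G_n=\sigma\big(\mathcal F_{\{y_1\le n\}},\ \chi_{j,\cdot}:j\le n\big),\qquad \mathcal G_n'=\sigma\big(\mathcal F_{\{y_1\ge n\}},\ \chi_{n,\cdot}\big).$$
By Theorem 3.3,
$$\mathbb E[\phi_x-\phi_{ne_1}\mid\mathcal G_n]=\chi_{n,x}=\mathbb E[\phi_{\theta_nx}-\phi_{ne_1}\mid\mathcal G_n'].\tag{3.1}$$

Each of these variables is bounded in $L^2$, uniformly in $\varepsilon$. Pass to a joint limit of $(\nabla\phi,\chi)$. The identities (3.1) survive, as one sees by testing against bounded continuous cylinder functions and using uniform integrability.

Invariant events of $\nabla\phi$ belong to both $\mathcal G_n$ and $\mathcal G_n'$, up to null sets. So (3.1) still holds after conditioning on almost any ergodic component. By linearity, $\chi=\mathbb E[X|\mathcal G_n]$ equals $\mathbb E[\theta_nX|\mathcal G_n']$. Therefore $\mathbb E[X\theta_nX]=\mathbb E[\chi\,\theta_nX]=\mathbb E\chi^2$. ∎

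## 4. The infrared bound

In this section $\mu$ is any mirror-positive measure.

### 4.1 Decay of correlations

Say that $F$ has *charge* $\lambda$ if $F(\phi+c)=e^{i\lambda c}F(\phi)$ for all $c\in\mathbb S$. Say that $F$ is *supported in* $A$ if it depends only on $\phi_A$. If $F$ and $G$ have the same charge, then $\bar FG$ is a function of the gradient.

Fix a mirror and a charge. On square-integrable functions supported in $\{\ell\cdot x\ge n\}$, consider the form $\langle F,G\rangle=\mathbb E[\overline{\theta F}G]$. It is positive semidefinite: multiply by $e^{-i\lambda\phi_z}$, with $z$ on the mirror, to reduce to charge $0$.

The translation $\tau_\alpha$ is symmetric for this form. It is nonnegative, by positivity in the mirror $\ell\cdot x=n-1$. It is a contraction, by iterated Cauchy–Schwarz and the bound $\langle F,\tau_\alpha^jF\rangle\le\|F\|_2^2$. So it induces a self-adjoint operator $T$ with $0\le T\le1$.

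Let $F$ be supported in $\{\ell\cdot x\le n\}$, let $G$ be supported in $\{\ell\cdot x\ge n\}$, and let $P$ be a real polynomial. Cauchy–Schwarz gives
$$|\mathbb E[\bar F\,P(\tau_\alpha)G]|\le\|F\|_2\,\langle G,P(T)^2G\rangle^{1/2}\le\|F\|_2\|G\|_2\max_{[0,1]}|P|.\tag{4.1}$$

Fix $m=2d+2$. For linearly independent normals $\ell_1,\dots,\ell_d$, put $D=\prod_i(1-\tau_{\alpha_i})^m$.

**Lemma 4.1.** *Let $\zeta$ be supported in $[-R,R]^d$, and set $\eta_x=\tau_xD\zeta$. Let $F$ have the same charge as $\zeta$. Suppose that, for some $i$, some sign and some $r\ge0$, $F$ is supported in $\{y:\pm\ell_i\cdot(x-y)\ge r\}$. Then*
$$|\mathbb E[\bar F\eta_x]|\le C_{d,R}(1+r)^{-m}\|F\|_2\|\zeta\|_2 .$$
*In particular, $|\mathbb E[\bar\eta_y\eta_x]|\le C_{d,R}(1+|x-y|)^{-m}\|\zeta\|_2^2$.*

*Proof.* For bounded $r$, use Cauchy–Schwarz. Otherwise apply (4.1) with normal $\pm\ell_i$ and $P(t)=t^j(1-t)^m$, where $j=r/2-O(1)$. The maximum of this polynomial on $[0,1]$ is $O(j^{-m})$. For the last claim, note that $\max_i|\ell_i\cdot(x-y)|\ge c|x-y|$. ∎

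### 4.2 The spectral measure

Define the probability measure $S_\lambda$ on $(\mathbb R/2\pi\mathbb Z)^d$ by
$$\mathbb Ee^{i\lambda(\phi_x-\phi_0)}=\int e^{ik\cdot x}\,S_\lambda(dk).$$
It is invariant under signed permutations of the coordinates. Put $v_\lambda=2\mathbb E[1-\cos\lambda(\phi_{e_1}-\phi_0)]$. Then
$$\int|1-e^{ik_j}|^2\,dS_\lambda=v_\lambda\qquad\text{for each }j.\tag{4.2}$$
Let $\Omega$ be the dual torus with the two points $0$ and $(\pi,\dots,\pi)$ removed.

**Proposition 4.2.**

*(i) On $\Omega$, $S_\lambda$ has a $C^1$ density $S_\lambda(k)$ with respect to $\bar dk$. Its $C^1$ norm on a compact set $K\subset\Omega$ is at most $C_Kv_\lambda$.*

*(ii) Let $\ell$ be a normal, and let $p\perp\ell$ with $0<|p|<1$. There is a finite measure $\rho_p$ on $(-1,1)$ such that, with $\sigma_p=(1-t^2)\rho_p$ and $u=2-2\cos s$,*
$$\int_{-\pi}^{\pi} e^{ijs}S_\lambda(p+s\ell)\,\bar ds=\int t^{|j|}\rho_p(dt),\qquad S_\lambda(p+s\ell)=\int\frac{\sigma_p(dt)}{(1-t)^2+tu}.\tag{4.3}$$

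*(iii) For $p\perp\ell$ with $|p|<1$, and $0<s\le\pi/2$, the function $uS_\lambda(p+s\ell)$ is nondecreasing in $u$, and $1/S_\lambda(p+s\ell)\in(0,\infty]$ is concave in $u$.*

*(iv) $S_\lambda(k)\le C_dv_\lambda/|k|^2$ for $0<|k|<1$.*

*Proof.* (i) Each $k\in\Omega$ admits independent normals with $e^{i\alpha_i\cdot k}\neq1$ for all $i$. Indeed, if some $k_i\notin\{0,\pi\}$, take $e_i$ and, for each $j\neq i$, a suitable one of $e_i\pm e_j$. Otherwise the vectors $e_i\pm e_j$ with $k_i\ne k_j$ span $\mathbb R^d$.

Apply Lemma 4.1 to $\zeta=e^{i\lambda\phi_{e_j}}-e^{i\lambda\phi_0}$. The measure
$$|1-e^{ik_j}|^2\prod_i|1-e^{i\alpha_i\cdot k}|^{2m}\,S_\lambda(dk)$$
has Fourier coefficients $O(v_\lambda(1+|x|)^{-m})$. So it has a density with $C^1$ norm $O(v_\lambda)$. For a suitable $j$, the prefactor does not vanish near the given point.

(ii) The map $(p,s)\mapsto p+s\ell$ is injective for $|p|<1$ and $s\in\mathbb R/2\pi\mathbb Z$. When $p\neq0$, its values lie in $\Omega$. Let $c_j(p)$ be the first integral in (4.3). It is real and even in $j$, by reflection invariance.

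Take a real smooth $\chi$ with compact support in $\{0<|p|<1\}$, and finitely many numbers $z_j$, $j\ge0$. The smooth function $\chi(p)\sum_jz_je^{ijs}$ has a Fourier series $\sum_xa_xe^{ik\cdot x}$ supported on $\{\ell\cdot x\ge0\}$. Positivity applied to $\sum_xa_xe^{i\lambda\phi_x}$ gives
$$\int\chi(p)^2\sum_{j,j'}z_j\bar z_{j'}\,c_{j+j'}(p)\,dp\ge0 .$$
By continuity, the Hankel matrix $(c_{j+j'}(p))$ is positive semidefinite for each $p$. By Hamburger's theorem, the $c_j(p)$, $j\ge0$, are the moments of a measure $\rho_p$. They tend to $0$, so $\rho_p$ is carried by $(-1,1)$. Summing the Fourier series gives the second formula.

(iii) The function $u/((1-t)^2+tu)$ is increasing in $u$. By Cauchy–Schwarz,
$$\frac1{S_\lambda(p+s\ell)}=\inf\Big\{\int g(t)^2\big((1-t)^2+tu\big)\,\sigma_p(dt):\ \int g\,d\sigma_p=1\Big\}.$$
This is an infimum of affine functions of $u$. The case $p=0$ follows by continuity.

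(iv) By symmetry, assume $k=(k_1,p)$ with $k_1\ge|k|/\sqrt d$. By (iii) and (i),
$$(2-2\cos k_1)\,S_\lambda(k)\le2S_\lambda(\pi/2,p)\le Cv_\lambda .\qquad∎$$

**Proof of Theorem 1(a).** Take the state given by Theorem 3.3 or Proposition 3.5. Integrate $1-\cos(k\cdot x)$ against $S_\lambda$. An atom at $0$ contributes nothing. On $0<|k|<1$ use (iv), and on the rest use (4.2). This proves the inequality.

If $d\ge3$, the characteristic functions of the $\phi_x-\phi_0$ are therefore equicontinuous at $0$. This gives tightness.

Let $X_n$ be uniform in $[-n,n]^d$ and independent of $\phi$, and put $\phi^{(n)}=\phi-\phi_{X_n}$. These fields are tight. Any limit is translation invariant and has gradient $\mu$.

To check the Gibbs property, fix a finite $A$ and $z\notin A$. On the event $X_n\notin A$, whose probability tends to $1$, the height $\phi^{(n)}_z$ is conditionally independent of the gradient given $\mathcal F_{A^c}$. The gradient marginal does not depend on $n$. So along the subsequence, $\mathbb E[g(\phi_z^{(n)})F]$ converges for bounded continuous $g$ and *all* bounded measurable gradient functions $F$. The conditional independence therefore passes to the limit. By Lemma 2.2, the limit is a Gibbs measure. ∎

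### 4.3 The singularity at the origin

Assume from now on that $v=\mathbb E(\phi_{e_1}-\phi_0)^2<\infty$. By (2.3), this holds in the setting of Theorem 1(b).

Let $\lambda\to0$ in $\lambda^{-2}S_\lambda$, using $\lambda^{-2}v_\lambda\le v$. By (4.2), Proposition 4.2(i) and (iv), and Arzelà–Ascoli, we obtain a measure $S$ on the dual torus minus $0$ with
$$\mathbb E\Big|\sum_xa_x\phi_x\Big|^2=\int|\hat a|^2\,dS,\qquad \hat a(k)=\sum_xa_xe^{ik\cdot x},\tag{4.4}$$
for all rapidly decaying $a$ with $\sum_xa_x=0$. The densities converge locally uniformly on $\Omega$. Hence $S$ has a continuous density there, and (4.2) and Proposition 4.2(ii)–(iv) hold for $S$ and $v$.

**Proposition 4.3.** *The limit $\kappa=\lim_{k\to0}|k|^2S(k)$ exists in $[0,\infty)$.*

*Proof.* By (iii), $\kappa=\lim_{s\to0}s^2S(se_1)$ exists. Let $\bar\kappa=\limsup_{k\to0}|k|^2S(k)$, which is finite by (iv). We may assume $\bar\kappa>0$. Call a sequence $k_n\to0$ *extremal* if $|k_n|^2S(k_n)\to\bar\kappa$.

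*Claim.* Suppose $k_n=p_n+s_n\ell$ is extremal, and $s_n,s_n'\in[c|k_n|,C|k_n|]$. Then $p_n+s_n'\ell$ is extremal.

To see this, write $u=2-2\cos s=y|k_n|^2$, and consider
$$g_n(y)=|k_n|^{-2}\Big(\frac1{S(p_n+s\ell)}-\frac{|p_n|^2+|\ell|^2u}{\bar\kappa}\Big),\qquad y\in[c^2/4,\,4C^2].$$
It is concave by (iii). By the definition of $\bar\kappa$, we have $\inf g_n\ge-o(1)$. It is $o(1)$ at the point corresponding to $s_n$, and that point stays away from the endpoints. Concavity forces $g_n\to0$ uniformly, which proves the claim.

By symmetry, it suffices to consider $k$ with nonnegative coordinates and largest coordinate $k_1$. Move along $e_1$ until the first coordinate equals $k_1+\dots+k_d$. Then subtract $k_j(e_1+e_j)$ for $j=2,\dots,d$. We arrive at $k_1e_1$. The claim applies to each of these $d$ moves, in both directions.

So a sequence is extremal if and only if its projection to the axis is extremal. Some extremal sequence exists, so $\kappa=\bar\kappa$. Then every sequence on the axis is extremal, and hence so is every sequence. ∎

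Together with (4.4), Poisson summation and dominated convergence, this proves all the second-moment statements of Theorem 1(b). The region $|k|\ge1$ has finite $S$-mass by (4.2). It contributes $O(1)$ to $\mathbb E(\phi_x-\phi_0)^2$ and $o(1)$ to $\mathbb E\Phi_L(h)^2$.

## 5. The central limit theorem

In this section $\mu$ is ergodic and mirror positive, has $v<\infty$, and satisfies (M). Write $x=(n,y)$ and $k=(s,p)$, with $y\in\mathbb Z^{d-1}$ and $p\in\mathbb R^{d-1}$. The measures $\rho_p$ and $\sigma_p$ now refer to $S$ and $\ell=e_1$.

### Step 1. A dense class of test functions

Let $b$ be a real function on $\mathbb R^d$ whose Fourier transform $\tilde b(r,q)$ in the last $d-1$ variables lies in $C_c^\infty(\mathbb R\times(\mathbb R^{d-1}\setminus\{0\}))$. Define $g$ by $\tilde g=(-\partial_r+|q|)\tilde b$, and put
$$Y=L^{-(d+2)/2}\sum_xg(x/L)\,\phi_x .$$
For large $L$, the coefficients sum to zero on each layer, by Poisson summation.

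Since $|\hat g(k)|=|k||\hat b(k)|$, these $g$ are dense in the real space $\dot H^{-1}$. By Proposition 4.3,
$$\|Y\|_2^2\to\kappa\|b\|_2^2,\qquad\|\Phi_L(h)-Y\|_2^2\to\kappa\|g+\operatorname{div}h\|^2_{\dot H^{-1}}.$$
It therefore suffices to prove that $Y\Rightarrow\mathcal N(0,\kappa\|b\|_2^2)$.

### Step 2. The measures $\sigma_p$

**Lemma 5.1.** *The masses of the $\sigma_p$ are bounded. There is $\epsilon(p)\to0$ such that the sets $J_p=\{t:\ |(1-t)/|p|-1|\le\epsilon(p)\}$ satisfy $\sigma_p(J_p)\to\kappa$ as $p\to0$. Moreover,*
$$e(\delta):=\limsup_{p\to0}\sigma_p(\{|t|\ge1-\delta\}\setminus J_p)\longrightarrow0\qquad\text{as }\delta\to0.$$

*Proof.* Since $(\pi,0)\in\Omega$, we have $\int(1+t)^{-2}\sigma_p(dt)=S(\pi,p)\le C$. This bounds the total mass. It also bounds the mass of $(-1,-1+\delta]$ by $C\delta^2$.

Push $\sigma_p$ forward to $[0,\infty]$ by $z=(1-t)/|p|$, and let $\sigma$ be a limit point as $p\to0$. Evaluate (4.3) at $s=a|p|$ and use Proposition 4.3. This gives
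$$\int\frac{\sigma(dz)}{z^2+a^2}=\frac{\kappa}{1+a^2}\qquad(a>0).$$
By uniqueness of Stieltjes transforms, $\sigma=\kappa\delta_1$ on $[0,\infty)$. This gives the sets $J_p$.

Finally, (4.3) with $s=\sqrt\delta$ gives $\sigma_p([1-\delta,1))\le(\delta^2+\delta)S(\sqrt\delta,p)$. The right side tends to $\kappa$ as $p\to0$ and then $\delta\to0$. ∎

### Step 3. Martingale approximation

Let $E_n=\mathbb E[\,\cdot\mid\mathcal G_n]$ and $\Delta_n=E_n-E_{n-1}$. Consider $X=\sum_{j,y}a_j(y)\phi_{(j,y)}$, involving finitely many layers $j$, with real coefficients whose transforms $\hat a_j$ are smooth and supported in $0<|p|<1$.

If $a_j=0$ for $j<n$, then (M) and (4.3) give
$$\|E_nX\|_2^2=\iint\Big|\sum_{j\ge n}t^{j-n}\hat a_j(p)\Big|^2\rho_p(dt)\,\bar dp.\tag{5.1}$$
The layers $j<n$ do not affect $\Delta_nX$. Subtracting (5.1) at $n-1$ from (5.1) at $n$, we get for every such $X$
$$\|\Delta_nX\|_2^2=\iint\Big|\sum_{j\ge n}t^{j-n}\hat a_j(p)\Big|^2\sigma_p(dt)\,\bar dp.\tag{5.2}$$

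Fix $A$ such that $b(r,\cdot)=0$ for $|r|\ge A-1$, and fix an even integer $N$. For $|j|N\le AL$, put
$$M_j=(E_{jN}-E_{(j-1)N})Y,\qquad Z_j=L^{-d/2}\sum_yb\Big(\frac{jN}L,\frac yL\Big)\big(\phi_{(jN,y)}-\phi_{((j-1)N,y)}\big).$$

**Lemma 5.2.** *As $L\to\infty$ and then $N\to\infty$,*
$$\sum_j\|M_j-Z_j\|_2^2\to0,\qquad\sum_j\|Z_j\|_2^2\to\kappa\|b\|_2^2 .$$

*Proof.* We have the orthogonal decomposition
$$M_j-Z_j=\sum_{i=0}^{N-1}\Delta_{jN-i}(Y-Z_j)-E_{(j-1)N}Z_j .$$
Put $\tilde b_j=\tilde b(jN/L,q)$ and $\beta_n=L^{-1}\sum_{i\ge0}t^i\,\tilde g((n+i)/L,q)$. By (5.1) and (5.2), with $p=q/L$,
$$\|M_j-Z_j\|_2^2=\frac1L\iint\Big[\frac{(1-t^N)^2}{1-t^2}|\tilde b_j|^2+\sum_{i=0}^{N-1}|\beta_{jN-i}-t^i\tilde b_j|^2\Big]\sigma_{q/L}(dt)\,\bar dq .$$
Here $q$ ranges over a compact set that avoids $0$. We bound the bracket in three ways.

- It is at most $CN$ for all $t$, since $N$ is even.
- For $|t|\le1-\delta$ it is at most $C/\delta+o(1)$, since $|\beta_n|\le C/(\delta L)$.
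- On $J_{q/L}$ it tends to $0$ uniformly. Indeed $L(1-t)\to|q|$ there, so $\beta_n$ is a Riemann sum for $\int_0^\infty e^{-|q|r}\,\tilde g(n/L+r,q)\,dr$, and this integral equals $\tilde b(n/L,q)$.

There are $O(L/N)$ indices $j$. Hence
$$\limsup_{L\to\infty}\sum_j\|M_j-Z_j\|_2^2\le\frac C{\delta N}+Ce(\delta),$$
which proves the first claim.

Next, by (4.3),
$$\|Z_j\|_2^2=\frac1L\iint|\tilde b_j|^2\,\frac{2(1-t^N)}{1-t^2}\,\sigma_{q/L}(dt)\,\bar dq .$$
The fraction is at most $N$ everywhere, is at most $2/\delta$ for $|t|\le1-\delta$, and tends to $N$ on $J_{q/L}$. Lemma 5.1 gives the second claim. ∎

### Step 4. A law of large numbers

**Lemma 5.3.** *For fixed $N$, as $L\to\infty$, we have $\mathbb E\max_jZ_j^2\to0$ and $\sum_j(Z_j^2-\mathbb EZ_j^2)\to0$ in $L^1$.*

*Proof.* For a local gradient function $\xi$, put
$$W_j[\xi]=L^{-(d-1)/2}\sum_yb(jN/L,y/L)\,\tau_{(jN,y)}\xi .$$
Then $\sqrt L\,Z_j=W_j[\phi_0-\phi_{-Ne_1}]$. Let $D$ be the operator of Lemma 4.1 for the normals $e_1,\ e_1+e_2,\ \dots,\ e_1+e_d$.

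*Reduction.* Let $\xi=\sum_xa_x\phi_x$ be local, with $\sum_xa_x=0$. The function $|\hat a|^2S$ is bounded near the circle $p=0$. By (4.4) and bounded convergence,
$$\limsup_{L\to\infty}\max_j\|W_j[\xi]\|_2^2\le C\int_{-\pi}^\pi\frac{|\hat a(s,0)|^2}{|1-e^{is}|^2}\,ds .$$
On $p=0$, the symbol of $D$ is a trigonometric polynomial in $s$ with finitely many zeros. Its multiples by trigonometric polynomials are dense in $L^2(ds)$. So, with an arbitrarily small error in the seminorm on the left, we may replace $\phi_0-\phi_{-Ne_1}$ by $D\zeta$, where $\zeta$ is a finite real combination of increments along the axis.

The covariance bound of Lemma 4.1 is summable. So, with another arbitrarily small error, we may first truncate $\zeta$ to make it bounded, and then cut off $b$ smoothly to make it compactly supported.

It therefore suffices to treat $W_j=W_j[\eta]$, with $\eta=D\zeta$ bounded and local and $b$ compactly supported, and to prove
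$$\max_j\mathbb EW_j^4\le C,\qquad\operatorname{Var}\Big(L^{-1}\sum_jW_j^2\Big)\to0.\tag{5.3}$$

*Fourth moment.* Take four points of one layer. For each coordinate $i\ge2$, consider the gap between the two largest values and the gap between the two smallest values. Let $r$ be the largest of all these gaps.

Lemma 4.1, with the normal $e_1+e_i$, bounds the mean of the product of the four translates of $\eta$ by $C(1+r)^{-m}$. At most $C(L(1+r))^{2(d-1)}$ quadruples in the support have a given value of $r$. Since $m\ge2d$, summing over $r$ proves the first part of (5.3).

*Decorrelation.* Let $F$ be a translate of $W_j^2-\mathbb EW_j^2$ supported in $[0,2R]\times[-BL,BL]^{d-1}$, where $R$ and $B\ge1$ are constants. Use the mirror $x_1=0$, and put
$$\Gamma_j(r)=\langle F,T^rF\rangle=\mathbb E[\theta F\cdot\tau_{2re_1}F].$$
Take $r_L=\lceil2BL\rceil$, and write $b_y=b(jN/L,y/L)$. Since $\mathbb EF=0$, there is a layer $n\ge4BL$ such that
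$$\Gamma_j(r_L)=\sum_z\ L^{-(d-1)}\sum_yb_yb_{y+z}\,\mathbb E\big[\theta F\;\eta_{(n,y)}\,\eta_{(n,y+z)}\big].$$

Given $z$, choose $i$ with $|z_i|=|z|_\infty$. In the direction $e_1+e_i$, the later of the two points is ahead of the other point, and of the support of $\theta F$, by at least $|z|_\infty$. By Lemma 4.1, the term indexed by $z$ is $O((1+|z|)^{-m})$, uniformly in $L$ and $j$.

For fixed $z$, Lemma 3.4 and the mean ergodic theorem for $\tau_{e_2}$ show that the variance of
$$L^{-(d-1)}\sum_yb_yb_{y+z}\,\eta_{(n,y)}\eta_{(n,y+z)}$$
tends to $0$. This is uniform in $j$, since the weights are uniformly slowly varying. As $F$ is centred and bounded in $L^2$, the term indexed by $z$ tends to $0$. Dominated convergence gives $\max_j\Gamma_j(r_L)\to0$.

The numbers $\Gamma_j(r)$ are the moments of a measure on $[0,1]$ of bounded mass. By Hölder's inequality, $\Gamma_j(r)\to0$ uniformly in $j$ and in $r\ge\delta L$, for each $\delta>0$.

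By (4.1), it follows that $\operatorname{Cov}(W_{j'}^2,W_j^2)\to0$ uniformly over $j-j'\ge\delta L$. The remaining pairs contribute $O(\delta)$ to the variance in (5.3). ∎

### Step 5. Conclusion

Let $N=N(L)\to\infty$ slowly enough. Lemmas 5.2 and 5.3 give
$$\mathbb E\max_jM_j^2\to0,\qquad\sum_jM_j^2\to\kappa\|b\|_2^2\quad\text{in }L^1 .$$
For a martingale difference array, these two conditions imply $\sum_jM_j\Rightarrow\mathcal N(0,\kappa\|b\|_2^2)$ [Mc]. Finally, by orthogonality,
$$\Big\|Y-\sum_jM_j\Big\|_2^2=\|Y\|_2^2-\sum_j\|M_j\|_2^2\to0 .$$
With Theorem 3.3 and Proposition 3.5, this proves Theorem 1(b). ∎

## 6. Non-degeneracy for real heights

Let $\mathbb S=\mathbb R$ and $\int t^2f<\infty$. We prove Theorem 1(c) by a Cramér–Rao bound. Since $f$ is only measurable, we first extract a smooth part of the interaction.

**Good and bad vertices.** For odd $x$, put
$$\xi_x=\phi_x-\phi_{x+e_1},\qquad\omega_x=(\phi_y-\phi_{x+e_1})_{y\sim x}\in\mathbb R^{2d-1}.$$
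Given the even heights, the $\xi_x$ are independent. Each has density $\prod_yf(\xi-\omega_y)/w(\omega)$ at $\omega=\omega_x$, with $w$ as in Lemma 2.1. Write $\langle\cdot\rangle_\omega$ for the mean under this density.

The function $w$ is continuous and integrable. On the open set $\{w>0\}$, the functions $\langle\xi\rangle_\omega$ and $c(\omega)=\operatorname{Cov}_\omega(\xi,\tanh\xi)>0$ are continuous.

Given $\varepsilon>0$, choose $0\le\psi\in C_c^\infty(\{w>0\})$ with $\psi^4<w$ on its support and $\int(w-\psi^4)\le\varepsilon$. Then choose a smooth function $\mathfrak m(\omega)$ so close to $\langle\xi\rangle_\omega$ on that support that
$$\varpi(\omega,\xi)=\frac{\psi(\omega)^4}{w(\omega)}\Big(1+\frac{\mathfrak m(\omega)-\langle\xi\rangle_\omega}{c(\omega)}\big(\tanh\xi-\langle\tanh\xi\rangle_\omega\big)\Big)\in[0,1].$$
Given $\phi$, independently label each odd $x$ *good* with probability $\varpi(\omega_x,\xi_x)$, and *bad* otherwise. Given the even heights, $x$ is good with probability $\psi^4/w$. On that event, $\xi_x$ has conditional mean $\mathfrak m(\omega_x)$.

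A spanning tree of $Q$ containing the edges at its centre gives $\int(1-\varpi)\,d\mathsf m_Q\le\varepsilon$. Apply Lemma 2.3 to the most frequent residue class modulo $4$. For small $\varepsilon$, any $n$ given odd vertices are all bad with probability at most $(C\varepsilon)^{n/4^d}$.

Join two even vertices if they share a bad neighbour, and let $\mathcal C(y)$ be the cluster of $y$. Fix $\varepsilon$ so small that, by counting paths, the cluster diameters have uniform exponential tails.

**A deformation.** Fix a nonzero $u\in C_c^\infty(\mathbb R^d)$ with $u\ge0$. For even $y$, set
$$t(y)=\min_{y'\in\mathcal C(y)}u(y'/L).$$
Then $t$ depends only on the labels, vanishes outside $L\operatorname{supp}u$, and is constant on the neighbours of each bad vertex. Also $\|t(y)-u(y/L)\|_4\le C/L$. Hence the oscillation $o_x$ of $t$ over the neighbours of an odd vertex $x$ satisfies $\|o_x\|_4\le C/L$.

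Condition on all labels, and on the even heights outside a large box. The even heights inside have density proportional to
$$\prod_{x\text{ good}}\psi(\omega_x)^4\prod_{x\text{ bad}}(w-\psi^4)(\omega_x).$$
The bad factors are constant along lines in the direction $t$. So, if $t\neq0$, the density on each such line is a constant times the fourth power of a smooth compactly supported function.

Let $\partial_t$ be the derivative in this direction, and put $J=-\sum_{x\text{ good}}\partial_t\log\psi(\omega_x)^4$. Integration by parts along these lines gives
$$\mathbb EJ^2=\mathbb E\,\partial_tJ\le C\sum_x\mathbb E\big[1_{x\text{ good}}\,\psi(\omega_x)^{-2}o_x^2\big]\le CL^{d-2}.$$
The last step uses Cauchy–Schwarz and $\mathbb E[1_{x\text{ good}}\psi^{-4}]=\mathbb E[1_{\psi>0}/w]\le C$.

Now let $X=\Phi_L(\nabla u)=\sum_xa_x\phi_x$. The coefficients are supported on $O(L^d)$ vertices and satisfy
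$$a_x=L^{-(d+2)/2}\big(-\Delta u(x/L)+O(1/L)\big).$$
Let $\bar X$ be the conditional mean of $X$ given the labels and the even heights. Then $\partial_t\bar X=\sum_xa_xt(x)$, where for odd $x$ we define
$$t(x)=t(x+e_1)+1_{x\text{ good}}\,\partial_t\mathfrak m(\omega_x).$$
For every $x$, we have $\mathbb E|t(x)-u(x/L)|\le C/L$. A second integration by parts gives
$$\mathbb E[XJ]=\mathbb E\,\partial_t\bar X=L^{(d-2)/2}\Big(\int|\nabla u|^2+o(1)\Big).$$
By Cauchy–Schwarz, $\liminf\mathbb EX^2>0$. Since $\mathbb EX^2\to\kappa\int|\nabla u|^2$, we conclude that $\kappa>0$. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** We use two known facts about uniform homomorphisms [BHM; CPST, Sections 2 and 4]. First, the law is stochastically increasing in the boundary values. Second, $\mathbb E^0_\Lambda\phi_0^2$ is increasing in $\Lambda$ among sets with even outer boundary.

Take $f=\frac12 1_{\{\pm1\}}$. On homomorphisms, $\mathsf F$ is a constant minus the specific entropy. Theorem 1 and Fatou's lemma give a translation-invariant random homomorphism $\phi$, with $\mathbb E\phi_0^2<\infty$, whose gradient has maximal specific entropy. Since $\phi_0$ has finite entropy, heights and gradients have the same specific entropy.

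Define $\tilde\phi$ by changing the sign of $\phi$ on every infinite component of $\{\phi<0\}$. Such components are bordered by zeros. So $\tilde\phi$ is again a translation-invariant homomorphism, and all its negative components are finite.

In a box, $\phi$ is determined by $\tilde\phi$ and the signs of $\phi$ on the boundary of the box. Hence $\tilde\phi$ also has maximal specific entropy. The resampling argument of Lemma 2.2, applied to the heights, shows that its law is a Gibbs measure. Condition on the tail event that $\tilde\phi$ is even on the even sublattice, which has probability $\frac12$.

Fix $\Lambda$, and let $\Lambda'\supset\Lambda$ be a large finite set with even outer boundary. Let $K$ be the union of the negative components that meet the complement of $\Lambda'$. Put $V=\Lambda'\setminus(K\cup\partial K)$, where $\partial$ denotes the outer boundary.

The event $\{V=V_0\}$ is determined by the heights outside $V_0$. The set $\partial V$ consists of even vertices with nonnegative heights. By the Gibbs property, the two facts above, and sign symmetry under zero boundary values,
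$$\mathbb E\max(\tilde\phi_0,0)^2\ge\tfrac12\,\mathbb P(V\supset\Lambda)\;\mathbb E^0_\Lambda\phi_0^2 .$$
The negative components are finite, so $\mathbb P(V\supset\Lambda)\to1$ as $\Lambda'\uparrow\mathbb Z^d$. The left side is finite and does not depend on $\Lambda$. ∎

**Proof of Corollary 3.** The potential is soft, so Theorem 1(b) applies to every ergodic equilibrium state.

Lammers [La] proved that in the delocalized phase $\mathbb E^0_{[-n,n]^2}\phi_0^2\ge c\log n$. Regev and Stephens-Davidowitz [RS] proved that the covariance of a discrete Gaussian on a coset of a lattice is at least that of the centred discrete Gaussian on the lattice. So the conditional variance of $\phi_0$, given any heights outside $[-n,n]^2$, is at least $c\log n$.

Take $n=|x|_\infty-1$. Then $\mathbb E(\phi_x-\phi_0)^2\ge(c-o(1))\log|x|$, and hence $\kappa\ge\pi c>0$. ∎
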